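\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newcommand{\titre}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\diag}{\operatorname{diag}}

\title{Mobiles and the number of bipartite planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of labelled bipartite planar graphs with $n$ vertices is asymptotic to $g\,n^{-7/2}\gamma^n n!$ for some positive constants $g$ and $\gamma$. Estimates of the same form hold for connected and for 2-connected graphs, and the number of components of a random bipartite planar graph converges to a shifted Poisson law.

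The 3-connected components of a bipartite graph carry an Ising model. We solve this model using a known bijection with mobiles, which we rederive from the master bijection of Bernardi and Fusy. Counting graphs rather than maps requires evaluating the solution at a negative weight. The main step is to continue the series of mobiles to this weight and to show that the first singularity met is a fold.
\end{abstract}

\maketitle

\section{Introduction}

The enumeration of labelled planar graphs rests on that of planar maps. A graph decomposes into 3-connected components, and by Whitney's theorem each component has only two embeddings. Bender, Gao and Wormald~\cite{BGW} counted 2-connected planar graphs in this way. Gim\'enez and Noy~\cite{GN} then showed that the number of planar graphs with $n$ vertices is asymptotic to a constant times $n^{-7/2}\gamma_0^n\,n!$, with $\gamma_0\approx 27.23$. The method extends to classes defined by a condition on the 3-connected components~\cite{GNR}.

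Bipartite planar graphs are not such a class, since any graph becomes bipartite when its edges are subdivided. Their enumeration is one of the open problems of the area; see the survey~\cite{Noy}. One has to count 3-connected maps with an arbitrary 2-colouring of the vertices, according to vertices, monochromatic edges and bichromatic edges. This is an Ising model. The series-parallel case, in which there are no 3-connected components, was treated by Ru\'e and Weller (see~\cite{We}). The closest earlier work is that of Noy, Requil\'e and Ru\'e~\cite{NRR}. Starting from an algebraic equation of Bernardi and Bousquet-M\'elou~\cite{BBM}, they counted rooted 3-connected bipartite maps by edges, and found by computer elimination a series of degree 26. For graphs one needs in addition a variable for vertices, and the singular behaviour of the resulting series at a point defined by transcendental equations.

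In this article we solve the problem. The number $g_n$ of bipartite planar graphs on the vertex set $\{1,\ldots,n\}$ satisfies
$$g_n\sim g\,n^{-7/2}\gamma^n\,n!$$
for some constants $g,\gamma>0$ (Theorem~\ref{thm:main}). The proof needs no machine computation. A numerical evaluation, which is not part of the proof, gives $\gamma\approx 10.2$.

We use a bijection with mobiles, which can be presented in the framework of Bernardi and Fusy~\cite{BF}: endow each map of a class with a canonical orientation, and let the master bijection turn it into a tree defined by local conditions. In Section~\ref{sec:bij} we do this for the duals of bipartite maps. The resulting bijection is due to Bouttier, Di Francesco and Guitter~\cite{BDG}, and its interpretation by orientations appears in~\cite{BFhyp}. In Section~\ref{sec:maps} we give an extra weight $\si$ to vertices of degree 2, a device of Bousquet-M\'elou and Schaeffer~\cite{BMS}. This yields the 3-connected Ising series in terms of a single rational function with three parameters. In Section~\ref{sec:graphs} we count graphs, assuming a theorem on networks whose proof is postponed to Section~\ref{sec:proof}.

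The new difficulty is that planar graphs correspond to a \emph{negative} value of $\si$. The usual theorems on positive systems and on composition schemes therefore do not apply as they stand. We combine two facts instead. The mobiles show that the first derivatives of the series of rooted maps remain finite, whatever the sign of $\si$. The series of 3-connected maps, on the other hand, are still evaluated at positive arguments. The first fact keeps a certain $2\times2$ matrix positive definite. By the second, this definiteness gives bounds which confine the parameters to a region where the mobile solution is under control.

\section{Maps, networks and orientations}\label{sec:def}

This section collects the definitions and the known results that we use.

\titre{Maps.}
A \emph{map} is a connected multigraph embedded in the oriented sphere, up to deformation. It is \emph{rooted} if a corner is marked (equivalently an oriented edge, when there are edges), and \emph{pointed} if a vertex is marked. A map is \emph{bicoloured} if its vertices are coloured black and white in an arbitrary way. An edge has \emph{type} 0 if its ends have the same colour, and type 1 otherwise. A \emph{bipartite map} is a bicoloured map without edges of type 0. The root vertex is black unless stated otherwise.

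For $i\in\{0,1\}$, let $T_i(x,d_0,d_1)$ count rooted 3-connected bicoloured maps whose root edge has type $i$. Here $x$ marks the vertices not on the root edge, and $d_j$ marks the non-root edges of type $j$. We write $T_{ij}=\partial T_i/\partial d_j$ and $T'=(T_{ij})$. We need three simple facts.
\begin{itemize}
\item The matrix $T'$ is symmetric, since $x^2T_i$ is the derivative in $d_i$ of the series of unrooted maps weighted by $1/|\mathrm{Aut}|$.
\item For nonnegative arguments $d_0T_{i0}+d_1T_{i1}\geq 5T_i$, since a 3-connected map has at least 6 edges.
\item The series $T_i$ is analytic near every point with $x=0$, since the number of edges is at most three times the number of vertices.
\end{itemize}
We identify a pair $d=(d_0,d_1)$ with the element $d_0+\varepsilon d_1$ of the algebra defined by $\varepsilon^2=1$, and we set
$$S(x,d)=S_0+\varepsilon S_1=\frac{xd^2}{1+xd}.$$
The Jacobian matrix $S'=(\partial S_i/\partial d_j)$ is that of multiplication by $1-(1+xd)^{-2}$. It is symmetric, with eigenvectors $(1,\pm1)$.

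\titre{Networks.}
Graphs are simple and labelled. Let $G(x)$ and $C(x)$ be the exponential generating functions of bipartite planar graphs and of connected ones. Let $B(x,y)$ be that of the 2-connected ones, including the single edge, with $y$ marking edges. We write $B(x)=B(x,1)$.

A \emph{network} is a connected graph with two ordered unlabelled \emph{poles}, which is a single edge or becomes a 2-connected planar graph once the poles are joined. The \emph{type} of a bipartite network is the parity of the distance between its poles. Let $D_i(x,y)$ count bipartite networks of type $i$ by non-pole vertices and edges.

A network is, in a unique way, an edge, a series composition, a parallel composition, or a 3-connected graph with one edge deleted and networks substituted for the other edges~\cite{Wa,BGW}. Types add modulo 2 in series and must agree in parallel. In the last case the 3-connected graph inherits a bicolouring, and each edge receives a network of its own type. Hence series networks are counted by $S(x,D)$, and
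\begin{equation}\label{eq:net}
\begin{aligned}
\log(1+D_0)&=S_0(x,D)+\tfrac12T_0(x,D),\\
\log(1+D_1)&=S_1(x,D)+\tfrac12T_1(x,D)+\log(1+y).
\end{aligned}
\end{equation}
The factor $\frac12$ comes from Whitney's theorem. The non-series networks are counted by $N=D-S$, and we have $S=xND$ and $(1+xD)(1-xN)=1$. As in~\cite{GN},
\begin{equation}\label{eq:BCG}
\frac{\partial B}{\partial y}=\frac{x^2}{2}\,\frac{1+D_1}{1+y},\qquad xC'(x)=x\exp B'\big(xC'(x)\big),\qquad G=\exp C.
\end{equation}

There is a similar decomposition for maps~\cite{Tu,NRR}. Let $d_i$ count rooted nonseparable bicoloured maps with at least two edges and a root edge of type $i$. Give weight $x$ to each vertex not on the root edge and weight $t_j$ to each non-root edge of type $j$. Parallel compositions are now ordered, so that
\begin{equation}\label{eq:mapnet}
t_i=\frac{d_i}{1+d_i}-S_i(x,d)-T_i(x,d),\qquad i=0,1.
\end{equation}

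\titre{Orientations and mobiles.}
We consider pointed maps in which each edge is either oriented (\emph{1-way}) or not (\emph{0-way}). Let $\mathcal O$ be the set of those in which no edge enters the marked vertex $v_0$, every vertex can be reached from $v_0$ along 1-way edges, and there is no counterclockwise directed cycle when a face incident to $v_0$ is taken as the outer face.

A \emph{mobile} is here a plane tree with round and square vertices, with no edge between two round vertices, and with dangling half-edges called \emph{buds} at square vertices. Its \emph{excess} is the number of edges having a round end minus the number of buds.

Given an element of $\mathcal O$, call its vertices round and put a square vertex in each face. Replace each 0-way edge by its dual edge. Replace each 1-way edge by an edge from its head to the square vertex on its right, together with a bud at the square vertex on its left. Finally delete $v_0$. We denote this construction by $\Phi_0$. The following is the master bijection of~\cite[Section 8]{BF}, restricted to orientations without 2-way edges.

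\begin{theo}[Bernardi and Fusy]\label{thm:master}
The mapping $\Phi_0$ is a bijection from $\mathcal O$ to the set of mobiles of excess $0$.
\end{theo}

\section{Mobiles for bipartite maps}\label{sec:bij}

\subsection{The canonical orientation}
The dual of a bipartite map is a \emph{hypermap}: its faces are dark or light, and each edge separates a dark face from a light one. Give each edge the \emph{direction} for which the dark face is on the right. Face contours are then closed directed walks, so the hypermap is strongly connected.

In a pointed hypermap, let $\ell(u)$ be the directed distance from $v_0$ to $u$. The \emph{increment} of an edge directed from $u$ to $u'$ is $\ell(u')-\ell(u)\leq1$. In the \emph{canonical orientation}, the edges of increment 1 are 1-way, following their direction, and the others are 0-way. There is no cycle of 1-way edges and every vertex can be reached from $v_0$. Hence this orientation is in $\mathcal O$.

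\subsection{Specializing the master bijection}
A \emph{balanced mobile} is a mobile whose square vertices are dark or light, subject to the following conditions.
\begin{itemize}
\item Each edge joins a dark vertex to a round or a light vertex, and buds occur only at light vertices.
\item Each dark--light edge carries an integer increment $\leq0$. The other edges and the buds have increment 1.
\item The increments around each square vertex add up to 0.
\end{itemize}

\begin{prop}[see \cite{BDG,BFhyp}]\label{prop:bij}
Pointed hypermaps are in bijection with balanced mobiles. Dark and light faces correspond to dark and light vertices of the same degree, buds included. Unmarked vertices correspond to round vertices.
\end{prop}

\begin{proof}
Apply $\Phi_0$ to the canonical orientation, carrying colours and increments along. The result is a balanced mobile.

Conversely, take a balanced mobile. Summing the increments around the dark vertices, and then around the light ones, shows that its excess is 0. By Theorem~\ref{thm:master} it comes from a unique element of $\mathcal O$. This is a hypermap whose 1-way edges have a dark face on the right. The increments add up to 0 around each face, so they are the differences of a function $\ell$ with $\ell(v_0)=0$. As increments are at most 1, this function is at most the directed distance from $v_0$. Equality holds because every vertex is reached along edges of increment 1. So the orientation is the canonical one.
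\end{proof}

\section{Counting bicoloured maps}\label{sec:maps}

\subsection{Counting bipartite maps by degrees}
Let $m_k$ count rooted bipartite maps whose root vertex has degree $k$, with weight $q_j$ per non-root vertex of degree $j$ and weight $h$ per face. Thus $m_0=h$. Set $V(\xi)=\sum_{j\geq1}q_j\xi^j/j$, and define
$$X(z)=rz+\sum_{k\geq0}a_kz^{-k},\qquad Y(z)=X(1/z)$$
by the condition
\begin{equation}\label{eq:X}
Y(z)-V'(X(z))=\frac{h}{rz}+O(z^{-2}),
\end{equation}
where $O(z^{-2})$ contains only powers $z^{-k}$ with $k\geq2$. Explicitly, $a_k=[z^k]V'(X)$ and $r^2=h+r[z^{-1}]V'(X)$. These equations determine $r=\sqrt h+\cdots$ and the $a_k$ as power series in the $q_j$.

The next lemma is a standard computation for the two-matrix model~\cite[Chapter~8]{Ey}. Its proof applies both to formal series and to Laurent expansions on the unit circle.

\begin{lem}\label{lem:var}
Suppose that $X,V,h$ depend on parameters and satisfy~\eqref{eq:X}. Let $\de$ be a derivative with respect to the parameters, and let $f_k=[z^k](\de V)(X(z))$. Then
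\begin{equation}\label{eq:omega}
\omega_\de:=z(X'\de Y-Y'\de X)=\de h+\sum_{k\geq1}kf_k\,(z^k+z^{-k}).
\end{equation}
Moreover, the quantity $\langle g\rangle=[z^0]\,g(X)\,zX'Y$ satisfies
\begin{equation}\label{eq:var}
\de\langle g\rangle=\langle\de g\rangle+[z^0]\,g(X)\,\omega_\de.
\end{equation}
\end{lem}

\begin{proof}
Let $W=Y-V'(X)$. Then
$$\omega_\de=z(X'\de W-W'\de X)+z\partial_z\big((\de V)(X)\big).$$
By~\eqref{eq:X} the first term is $r\,\de(h/r)+(h/r)\,\de r+O(z^{-1})=\de h+O(z^{-1})$. This gives the coefficients of $z^k$ in $\omega_\de$ for $k\geq0$. The others follow from $\omega_\de(1/z)=\omega_\de(z)$. The two sides of~\eqref{eq:var} differ by the constant term of $z\partial_z\big(g(X)Y\de X\big)$, which is 0.
\end{proof}

\begin{prop}\label{prop:mk}
For $k\geq0$ we have $\partial_hm_k=[z^0]X^k$ and $m_k=\langle\xi^k\rangle$.
\end{prop}

\begin{proof}
Cut an edge of a balanced mobile. Let $\alpha_k$ and $\beta_k$ count the possible subtrees on the dark side and on the light side of an edge of increment $-k$. Let $\varrho$ count the subtrees on the round side of an edge. Set $X_\bullet=\varrho z+\sum_k\beta_kz^{-k}$ and $X_\circ=z+\sum_k\alpha_kz^{-k}$. Decomposing at the top vertex gives
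$$\alpha_k=[z^k]V'(X_\bullet),\qquad\beta_k=[z^k]V'(X_\circ),\qquad\varrho=\frac{h}{1-[z^{-1}]V'(X_\bullet)}.$$
This system has a unique solution. By~\eqref{eq:X} it is $X_\bullet(z)=X(rz)$, $X_\circ(z)=X(z/r)$.

The series $\partial_hm_k$ counts maps with a marked face. By duality and Proposition~\ref{prop:bij}, it counts balanced mobiles rooted at a corner of a dark vertex of degree $k$. Hence it equals $[z^0]X_\bullet^k=[z^0]X^k$.

By Lemma~\ref{lem:var} we have $\omega_{\partial_h}=1$, so $\partial_h\langle\xi^k\rangle=[z^0]X^k$ as well. At $h=0$ we have $r=0$, and $a_k=r^k\beta_k$ shows that $X'=0$. So $m_k$ and $\langle\xi^k\rangle$ both vanish at $h=0$.
\end{proof}

\subsection{A parametrization for bicoloured maps}
From now on $h=1$ and
$$V(\xi)=-x\log(1-\ka\xi)+\si\xi^2/2.$$
Thus a vertex of degree $j$ is either ordinary, with weight $x\ka^j$, or \emph{special}, with degree 2 and weight $\si$. Smoothing out the special vertices gives a bicoloured map. Its edges of types 0 and 1 have weights $\si\ka^2/(1-\si^2)$ and $\ka^2/(1-\si^2)$. Rooted bicoloured maps with these edge weights, and weight $x$ per non-root vertex, are counted by
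$$M=\sum_{k\geq0}\ka^km_k=\Big\langle\frac1{1-\ka\xi}\Big\rangle.$$
A map with $e$ edges and $k$ non-root vertices has $1+e-k$ faces. Proposition~\ref{prop:mk} therefore gives $M+\frac\ka2M_\ka-xM_x=[z^0](1-\ka X)^{-1}$, where subscripts denote partial derivatives in the variables $(x,\ka,\si)$. The constant term of~\eqref{eq:X} becomes
\begin{equation}\label{eq:euler}
(1-\si)\,a_0=x\ka\Big(M+\frac\ka2M_\ka-xM_x\Big).
\end{equation}

We now solve~\eqref{eq:X}. For $\theta=(p,v,\si)\in\RR^3$ set $w=p^2v$ and
$$\tau=1-\si^2-2\si w-\frac{w^2}{(1-p^2)^2},\qquad Q=1+\si p^2+\frac w{1-\si}+\frac{wp^2}{1-p^2}.$$
Let $\Omega$ be the open set defined by $|p|<1$, $|\si|<1$, $\tau>0$, $Q>0$ and
\begin{equation}\label{eq:Omega}
|\si p|+\frac{|wp|}{(1-p^2)(1-|p|)}<1.
\end{equation}
For $\theta\in\Omega$ define
\begin{equation}\label{eq:param}
\begin{gathered}
r=\tau^{-1/2},\qquad\ka=\frac p{rQ},\qquad x=\frac v\tau\Big(1-\si p^2-\frac{wp^2}{(1-p^2)^2}\Big),\\
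X(z)=r\Big(z+\frac{pv}{1-\si}+\frac\si z+\frac w{z-p}\Big).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:param}
For $\theta\in\Omega$, the function $1-\ka X$ has an analytic logarithm near the unit circle, and~\eqref{eq:X} holds for the Laurent expansions on this circle.
\end{lem}

\begin{proof}
By continuity we may assume $p\neq0$. The definition of $Q$ says that $\ka X(1/p)=1$. Subtracting $\ka X(z)$ gives
\begin{equation}\label{eq:WH}
1-\ka X(z)=\frac{(1-pz)\,\Pi(z)}Q,\qquad\Pi(z)=1-\frac{\si p}z-\frac{wp}{(1-p^2)(z-p)}.
\end{equation}
By~\eqref{eq:Omega} we have $|\Pi-1|<1$ for $|z|\geq1$, which proves the first assertion.

The only possible finite pole of $W=Y-x\ka/(1-\ka X)-\si X$ in $|z|\geq1$ is $1/p$. It cancels because $\tau x=v\,\Pi(1/p)$. At infinity, the coefficients of $z$ and $z^0$ in $W$ vanish. The coefficient of $z^{-1}$ is $r(1-v-\si^2-\si w)+x/r$. This equals $1/r$, because $\tau(1-x)=1-v-\si^2-\si w$.
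\end{proof}

The mapping $\theta\mapsto(x,\ka,\si)$ is invertible at the origin. By uniqueness, the Taylor expansion of~\eqref{eq:param} is the formal solution of~\eqref{eq:X}. Hence the constant terms $M=\langle(1-\ka\xi)^{-1}\rangle$ and $m_2=\langle\xi^2\rangle$, computed on the unit circle, are analytic functions on $\Omega$ which extend the generating functions.

Call an analytic function of $\theta$ \emph{tame} if its differential is a linear combination of $\dd x$, $\dd\ka$, $\dd\si$ with analytic coefficients. This is a real restriction at points where $(x,\ka,\si)$ are not local coordinates. An analytic function of tame functions is tame. Since
\begin{equation}\label{eq:dV}
(\de V)(X)=-\log(1-\ka X)\,\de x+\frac{xX}{1-\ka X}\,\de\ka+\frac{X^2}2\,\de\si,
\end{equation}
Lemmas~\ref{lem:var} and~\ref{lem:param} give the following.

\begin{claim}\label{claim:tame}
The functions $M$ and $m_2$ are tame on $\Omega$.
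\end{claim}

In particular $M_x$ and $M_\ka$ extend analytically to $\Omega$, and~\eqref{eq:euler} holds on the component of $\Omega$ containing the origin.

\subsection{Counting 3-connected bicoloured maps}
Set
\begin{equation}\label{eq:t}
t_1=\frac{\ka^2M^2}{1-\si^2},\qquad t_0=\si t_1.
\end{equation}
Where $xt_1\neq0$, define $d_0,d_1$ by $U_0=1+x(1+d_0)$, $U_1=x(1+d_1)$ and the nonsingular linear system
\begin{equation}\label{eq:U}
M=1+t_0U_0+t_1U_1,\qquad(1-\si^2)\,m_2=\si+xt_1\big((1+\si^2)U_0+2\si U_1\big).
\end{equation}
The functions $t_i$ and $d_i$ are tame. We write $\Psi(\theta)=(x,d_0,d_1)$.

\begin{prop}\label{prop:3conn}
Near $\theta=0$ the functions $d_i$ extend analytically and satisfy~\eqref{eq:mapnet}.
\end{prop}

\begin{proof}
It is enough to check that the series $d_i(x,t_0,t_1)$ of nonseparable maps satisfy~\eqref{eq:U}. A rooted map is obtained from its root block by inserting a rooted map in each corner. This multiplies the weight of each edge of the block by $M^2$, and so gives the weights~\eqref{eq:t}. The block is a loop, a bridge, or has at least two edges.

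Consider bicoloured maps with an oriented root edge of type $i$ whose origin has a prescribed colour. Weight all the vertices, but not the root edge. By the above, these maps are counted by $xM^2U_i$. This gives the first equation.

For the second, regard the root vertex of a map counted by $m_2$ as special. The maps with no ordinary vertex are cycles, and contribute $\si/(1-\si^2)$. Otherwise the root lies on an oriented edge of a bicoloured map. Each half of this edge has weight $\ka\si/(1-\si^2)$ if it leads to a black vertex, and $\ka/(1-\si^2)$ if it leads to a white one. Summing over the colours of the two ends gives the equation.
\end{proof}

\section{Counting bipartite planar graphs}\label{sec:graphs}

Appending an edge to a network changes its type. So $xyD_0\leq D_1$ and $xyD_1\leq D_0$ coefficientwise. In particular the series $D_i(x):=D_i(x,1)$ have a common radius of convergence $R$. It is positive and finite, since these networks include all paths and form a subclass of the planar networks.

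For $0\leq x<R$, the point $P(x)=(x,D_0(x),D_1(x))$ is interior to the domain of convergence of $T_0$ and $T_1$. The Jacobian matrices of~\eqref{eq:mapnet} and~\eqref{eq:net} at this point are
$$K=\diag\Big(\frac1{(1+D_i)^2}\Big)-S'-T',\qquad L=\diag\Big(\frac1{1+D_i}\Big)-S'-\frac12T'.$$
Let $\nu=x(N_0+N_1)$. Since $S_0+S_1=\nu(D_0+D_1)$, we have $\nu<1$. The off-diagonal entry of $S'$ is thus $2xN_1(1-xN_0)\geq0$. Hence
\begin{equation}\label{eq:KL}
L_{ii}\geq K_{ii}+\frac{D_i}{(1+D_i)^2},\qquad|L_{01}|\leq|K_{01}|,
\end{equation}
and $L$ is positive definite whenever $K$ is. The next theorem is proved in Section~\ref{sec:proof}.

\begin{theo}\label{thm:net}
\emph{(i)} We have $R<1/3$. The series $D_i$ and the matrix $K$ have finite limits at $R$, and $K$ is positive definite on $[0,R]$.

\emph{(ii)} For real $y$ near $1$, the radius of convergence $R(y)$ of $D_i(\cdot,y)$ is analytic in $y$. Near $(R,1)$ we have
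$$D_i(x,y)=F_i(x,y)+H_i(x,y)\big(1-x/R(y)\big)^{3/2},$$
where $F_i,H_i$ are analytic and $H_0(R,1)$, $H_1(R,1)$ are not both zero.
\end{theo}

We now deduce our main result. Apart from the third step, the argument follows the scheme of~\cite{GN}.

\begin{theo}\label{thm:main}
Let $b_n$, $c_n$ and $g_n$ be the numbers of 2-connected, connected and arbitrary bipartite planar graphs on $\{1,\ldots,n\}$. Let $\rho=Re^{-B'(R)}$ and $\gamma=1/\rho$. There are constants $b,c>0$ such that
$$b_n\sim b\,n^{-7/2}R^{-n}n!,\qquad c_n\sim c\,n^{-7/2}\gamma^nn!,\qquad g_n\sim c\,e^{C(\rho)}n^{-7/2}\gamma^nn!.$$
The number of components of a uniformly random bipartite planar graph on $\{1,\ldots,n\}$ converges in law to $1+\mathrm{Poisson}(C(\rho))$.
\end{theo}

\begin{proof}
Say that a series has \emph{exponent} $\alpha$ at $R$ if it continues analytically to a slit disc $\{|x|<R+\epsilon\}\setminus[R,\infty)$ and equals $f_1+f_2\cdot(1-x/R)^\alpha$ near $R$, with $f_1,f_2$ analytic and $f_2(R)\neq0$. For $\alpha\in\{3/2,5/2\}$, its coefficients are then asymptotic to a nonzero constant times $n^{-\alpha-1}R^{-n}$; see~\cite[Chapter VI]{FS}.

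\titre{Networks.}
Write~\eqref{eq:net} as $N=\Gamma(x,y,N)$, where $D=N/(1-xN)$, $S=D-N$ and
$$\Gamma_0=e^{S_0+T_0/2}-1-S_0,\qquad\Gamma_1=(1+y)\,e^{S_1+T_1/2}-1-S_1.$$
These series have nonnegative coefficients. In each monomial the degree in $x$ is at most the total degree in $N_0,N_1$. For $y=1$ and $x\in[0,R]$, the matrix
$$I-\partial\Gamma/\partial N=\diag(1+D_i)\,L\;\partial D/\partial N$$
is invertible. The spectral radius of the nonnegative matrix $\partial\Gamma/\partial N$ is therefore never 1. It is 0 at $x=0$, so it is less than 1 at $x=R$.

Let $|x|=R$ and $x\neq R$. Both $N_i$ have positive coefficients at $x^2$ and $x^3$, so $|N_i(x)|<N_i(R)$. By the degree condition, $\Gamma$ is analytic at $(x,1,N(x))$. Its Jacobian matrix there is dominated by the one at $R$. By the implicit function theorem, $N$ and $D$ are analytic in both variables at $(x,1)$.

If $H_1(R,1)$ were zero, we would get $[x^n]D_1=O(n^{-7/2}R^{-n})$, while $D_0$ would have exponent $3/2$. This contradicts $xD_0\leq D_1$. Hence $H_1(R,1)\neq0$.

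\titre{2-connected graphs.}
A network has more edges than non-pole vertices. So $R(y)\geq R/y$ for $y\leq1$, and $R'(1)<0$. Integrate the first equation of~\eqref{eq:BCG} over $y\in[0,1]$. By the previous step, $B(x)$ is analytic at all points of the circle $|x|=R$ other than $R$.

Near $(R,1)$ we may use $R(y)-x$ as integration variable. The singular part of the integrand then has a primitive $\widetilde H(x,y)(R(y)-x)^{5/2}$, with $\widetilde H$ analytic and $\widetilde H(R,1)\neq0$. For a fixed $y_0<1$ close to 1, both the value of this primitive at $y_0$ and the integral over $[0,y_0]$ are analytic at $x=R$. So $B(x)$ has exponent $5/2$ at $R$.

\titre{The inequality $RB''(R)<1$.}
Take $y=1$ and $x<R$. Differentiating~\eqref{eq:net} gives $\partial_yD_1=\frac12(L^{-1})_{11}$. By~\eqref{eq:KL} and the definiteness of $K$,
$$\frac1{(L^{-1})_{11}}=L_{11}-\frac{L_{01}^2}{L_{00}}\geq\frac{D_1}{(1+D_1)^2}.$$
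Since $D_1\geq1$, it follows from~\eqref{eq:BCG} that
$$\partial_y^2B=\frac{x^2}8\Big((L^{-1})_{11}-1-D_1\Big)\leq\frac{x^2}8\cdot\frac{1+D_1}{D_1}\leq\frac{x^2}4.$$
A 2-connected graph other than the single edge has at least as many edges as vertices. So $x^2B''(x)\leq x^2+\partial_y^2B$. Thus $B''(R)\leq5/4$, and $RB''(R)<1$.

\titre{Connected and arbitrary graphs.}
By~\eqref{eq:BCG}, the series $xC'(x)$ is the inverse of $\psi(u)=ue^{-B'(u)}$. We have shown that $\psi'>0$ on $[0,R]$. With $Z=\sqrt{1-u/R}$ we have a convergent expansion
$$\psi(u)=\rho-\psi_2Z^2+\psi_3Z^3+\cdots,\qquad\psi_2>0,\quad\psi_3\neq0.$$
Inverting it expresses $xC'(x)$ as a series in $\sqrt{1-x/\rho}$, with no linear term and a nonzero cubic term. By Pringsheim's theorem the radius of convergence is $\rho$.

At the other points of the circle $|x|=\rho$, the value $u=xC'(x)$ satisfies $|u|<R$ by aperiodicity. Hence $|uB''(u)|<1$, and $\psi$ is locally invertible at $u$. So $xC'(x)$ has exponent $3/2$ at $\rho$. It follows that $C$, $e^C$ and $C^k/k!$ have exponent $5/2$. Their singular coefficients are in the ratios $1:e^{C(\rho)}:C(\rho)^{k-1}/(k-1)!$, which gives all the assertions.
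\end{proof}

\section{Proof of the singular expansion of networks}\label{sec:proof}

In this section we prove Theorem~\ref{thm:net}. We lift the curve $P(x)$ through $\Psi$ and follow the lift until it meets a fold. We take $y=1$ until the last step.

\subsection{Bounds from positive definiteness}

\begin{lem}\label{lem:bounds}
Let $x_1\leq R$, and suppose that $K$ is positive definite on $[0,x_1)$. Let $t_i$ be the right-hand side of~\eqref{eq:mapnet} at $P(x)$. Then for $0<x<x_1$,
$$x<0.32,\quad D_0<\tfrac12,\quad D_1<\tfrac43,\quad T_{ij}\leq2,\quad0.39\leq t_1\leq1,\quad-0.12\leq t_0<0.$$
Moreover $t_0$ is decreasing in $x$.
\end{lem}

\begin{proof}
Set $\La_i=S_i+T_i/2$. Then $1+D_0=e^{\La_0}$ and $1+D_1=2e^{\La_1}$, so that
\begin{equation}\label{eq:tL}
-t_0=\La_0-1+e^{-\La_0}+\tfrac12T_0,\qquad t_1=1-\tfrac12e^{-\La_1}-\La_1-\tfrac12T_1.
\end{equation}
In particular $t_0$ is negative and decreasing, and $t_1\leq1$.

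We first evaluate the quadratic form $K$ at the vector $D$. The matrix $S'$ is multiplication by $1-(1-xN)^2$, and $(1-xN)D=N$. So $D^{\mathsf T}S'D=\sum_i(D_i^2-N_i^2)$, and we get
$$\sum_i\Big(S_i(D_i+N_i)+5D_iT_i\Big)\leq\sum_i\Big(\frac{D_i}{1+D_i}\Big)^2.$$
The term $i=0$ on the left is at least $D_0\La_0=D_0\log(1+D_0)$, hence at least the term $i=0$ on the right. As $N_1\geq1$, this leaves
$$S_1(1+D_1)+5D_1T_1\leq\frac{D_1^2}{(1+D_1)^2}.$$
Therefore $T_1\leq1/20$ and $\La_1\leq D_1^2/(1+D_1)^3\leq4/27$. This gives $D_1<4/3$ and, by~\eqref{eq:tL}, $t_1\geq0.39$.

Next we evaluate $K$ at the vector $(1,2)=\frac32(1,1)-\frac12(1,-1)$. The eigenvalue of $S'$ on $(1,1)$ is $2\nu-\nu^2$, and the eigenvalue on $(1,-1)$ is at least $-2\nu-\nu^2$. Hence
$$8\nu-5\nu^2+T_{00}+4T_{01}+4T_{11}\leq e^{-2\La_0}+1\leq2.$$
Since $\nu<1$, this forces $T_{ij}\leq2$ and $x\leq\nu<0.32$. In particular $8\nu-5\nu^2\geq6\nu$.

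As long as $D_0\leq1/2$, we have $S_0=xN_0D_0+xN_1D_1\leq4\nu/3$ and $10T_0\leq T_{00}+4T_{01}$. Then
$$\tfrac92S_0+10T_0\leq1+e^{-2\La_0}.$$
The left side is at least $\frac92\La_0$, so $\La_0<2/5$ and $D_0<e^{2/5}-1<1/2$. Since $D_0(0)=0$, these bounds hold on the whole interval by continuity. Finally
$$-t_0\leq\tfrac12\La_0^2+\tfrac12T_0\leq\tfrac15S_0+\tfrac35T_0\leq0.06\big(\tfrac92S_0+10T_0\big)\leq0.12.\qedhere$$
\end{proof}

\subsection{Admissible parameters}
Call $\theta=(p,v,\si)$ \emph{admissible} if
$$0<p<1,\qquad0<v\leq\tfrac49,\qquad-\tfrac13\leq\si\leq0,\qquad w\leq(1-\si)(1-p)^2.$$
Call it \emph{critical} if the last inequality is an equality, that is, if $X'(1)=0$.

\begin{lem}\label{lem:adm}
Let $\theta$ be admissible. Then $\theta\in\Omega$, $\frac34v\leq x\leq\frac83v$ and $0<\ka\leq\frac32p$. Moreover $X'$ has no zero in $|z|\geq1$, except for a simple zero at $1$ when $\theta$ is critical.
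\end{lem}

\begin{proof}
We have $w/(1-p^2)\leq4/9$: use $v\leq4/9$ if $p\leq1/2$, and the last condition of admissibility otherwise. So $\tau\geq1/2$. Also $\tau\leq1-(\si+w)^2\leq1$ and $Q\geq2/3$. The left side of~\eqref{eq:Omega} is at most $\frac p3+\frac43\cdot\frac p{1+p}<1$. The bracket in the formula for $x$ lies between $1-p^2/(1+p)^2\geq3/4$ and $4/3$. This proves the first assertion.

We have $X'(z)/r=1-\si z^{-2}-w(z-p)^{-2}$. If $p\leq1/2$ and $|z|\geq1$, the last two terms have total modulus at most $\frac13+\frac49<1$. Let now $p\geq1/2$ and $z=e^{i\phi}$. Then
$$|1-\si z^{-2}|\geq(1-\si)\big(1-\tfrac12\sin^2\phi\big),\qquad|z-p|^2\geq(1-p)^2\big(1+2|z-1|^2\big).$$
Since $|z-1|^2\geq\sin^2\phi$, the product of the left sides exceeds $w$ unless $z=1$. Apply the maximum principle to $w/\big((1-\si z^{-2})(z-p)^2\big)$ in $|z|\geq1$. It shows that 1 is the only possible zero of $X'$ there.

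If $\theta$ is critical, then $1-\si=w\sum_{k\geq1}kp^{k-1}$, and so
\begin{equation}\label{eq:23}
\begin{aligned}
(z\partial_z)^2X(1)&=r\Big(1+\si+w\sum_{k\geq1}k^2p^{k-1}\Big)>0,\\
(z\partial_z)^3X(1)&=rw\sum_{k\geq1}(k-k^3)p^{k-1}<0.
\end{aligned}
\end{equation}
In particular the zero is simple.
\end{proof}

\begin{lem}\label{lem:kernel}
At a non-critical admissible point, $(x,\ka,\si)$ are local coordinates. At a critical point, the common kernel of $\dd x,\dd\ka,\dd\si$ is a line. It is spanned by a vector $\de$ for which $\de a_0$, $\de X(1)$ and $\de X'(1)$ are all nonzero.
\end{lem}

\begin{proof}
Let $\de$ be in the kernel. By~\eqref{eq:omega} we have $\omega_\de=0$. This says that the rational function $\eta=\de X/(zX')$ satisfies $\eta(1/z)=-\eta(z)$. By Lemma~\ref{lem:adm}, it has no pole in $|z|\geq1$, including infinity, except possibly a simple pole at 1 in the critical case. Hence $\eta=\lambda\frac{z+1}{z-1}$ for a constant $\lambda$, and $\lambda=0$ in the non-critical case. Since $p,w\neq0$, formula~\eqref{eq:param} shows that $\de X$ determines $\de$. So the kernel is trivial in the non-critical case, and has dimension at most 1 otherwise.

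Setting $z=1$ in~\eqref{eq:omega}, for an arbitrary tangent vector, gives an identity of 1-forms on $\Omega$:
\begin{equation}\label{eq:form}
X'(1)\;\dd\big(X(1)\big)=\vartheta_1\,\dd x+\vartheta_2\,\dd\ka+\vartheta_3\,\dd\si.
\end{equation}
The $\vartheta_j$ are analytic, and $\vartheta_1=p/(1-p)$ by~\eqref{eq:WH} and~\eqref{eq:dV}. At a critical point, \eqref{eq:form} is a nontrivial linear relation between $\dd x,\dd\ka,\dd\si$. So the kernel is a line.

Choose $\de$ with $\lambda=1$, so that $\de X=\frac{z+1}{z-1}\,zX'$. Expanding at infinity gives $\de a_0=2r$. Expanding in powers of $\log z$ gives $\de X(1)=2(z\partial_z)^2X(1)$ and $\de X'(1)=(z\partial_z)^3X(1)$. These are nonzero by~\eqref{eq:23}.
\end{proof}

\subsection{Lifting the curve of networks}
Let $\mu=M+\ka M_\ka$, an analytic function on $\Omega$. By~\eqref{eq:t}, the vector $t=(t_0,t_1)$ satisfies
\begin{equation}\label{eq:jac}
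\partial_\ka t=\frac{2\mu}{\ka M}\,t,\qquad\det\frac{\partial(t_0,t_1)}{\partial(\ka,\si)}=-\frac{2\mu t_1^2}{\ka M}.
\end{equation}

We first find the starting point. On the segment $\mathcal I=\{(p,0,0):0<p\leq1/\sqrt2\}$ we have $X=z$, $x=0$, $\ka=p$, $M=\mu=1$ and $t=(0,p^2)$. Near $\mathcal I$, the functions $x^2d_i$ are analytic, and $x/v$ is analytic and nonzero. By Proposition~\ref{prop:3conn}, $x^2d_i$ is divisible by $v^2$ when $p$ is small. By the identity theorem this holds along all of $\mathcal I$.

So $\Psi$ is analytic near $\mathcal I$, and~\eqref{eq:mapnet} holds there by analytic continuation. At $\theta_0=(1/\sqrt2,0,0)$ it gives $\Psi(\theta_0)=(0,0,1)=P(0)$. At this point $(x,\ka,\si)$ are local coordinates by~\eqref{eq:param}, hence so are $(x,t_0,t_1)$ by~\eqref{eq:jac}. The latter are analytic functions of $\Psi$ by~\eqref{eq:mapnet}. Therefore $\Psi$ is locally invertible at $\theta_0$.

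Let $x_*\leq R$ be maximal such that there is a continuous path $\theta:[0,x_*)\to\Omega$, starting at $\theta_0$, with the following properties for $0<x<x_*$:
\begin{itemize}
\item[(a)] $\theta(x)$ is admissible and not critical;
\item[(b)] $\Psi(\theta(x))=P(x)$, and~\eqref{eq:mapnet} holds in a neighbourhood of $\theta(x)$;
\item[(c)] $K$ is positive definite and $\mu>0$.
\end{itemize}
These properties hold for small $x$, because $K(0)=\diag(1,\frac14)$ and $t_0<0$ by~\eqref{eq:tL}. So $x_*>0$. Along such a path Lemma~\ref{lem:bounds} applies, and then~\eqref{eq:U} gives $0.8\leq M\leq2$. By Lemma~\ref{lem:kernel} and the argument used at $\theta_0$, the mapping $\Psi$ is locally invertible at each $\theta(x)$. In particular the path is unique.

By Lemma~\ref{lem:bounds} and monotonicity, $P(x)$ and $K$ have finite limits $P_*$ and $K_*$ as $x\to x_*$. Since $\Psi$ is tame, there is an analytic matrix $J$ such that $\dd\Psi=J\,(\dd x,\dd\ka,\dd\si)^{\mathsf T}$.

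\begin{lem}\label{lem:limit}
As $x\to x_*$, the path stays in a compact set of admissible points. Every accumulation point $\theta_*$ is critical, and $J(\theta_*)$ is invertible. The matrix $K_*$ is positive definite.
\end{lem}

\begin{proof}
We use Lemmas~\ref{lem:bounds} and~\ref{lem:adm} for $x\geq x_*/2$. The parameter $\si=t_0/t_1$ stays in a compact subset of $(-\frac13,0)$, and $v$ stays in a compact subset of $(0,\frac49)$. The inequality $p^2v\leq\frac43(1-p)^2$ keeps $p$ away from 1. By~\eqref{eq:t}, $\ka$ stays away from 0, hence so does $p$. This proves the first assertion.

At fixed $x$ and $\si$ we have $\partial_\ka d=K^{-1}\partial_\ka t$. Differentiate the first equation of~\eqref{eq:U} and use~\eqref{eq:jac}. We obtain $\ka M_\ka=\frac{2\mu}M\big(M-1+x\,t^{\mathsf T}K^{-1}t\big)$, that is,
$$\mu\,\big(2-M-2x\,t^{\mathsf T}K^{-1}t\big)=M^2.$$
By (c) the bracket lies in $(0,2)$. So $\mu\geq M^2/2$ stays away from 0. Next, by~\eqref{eq:jac},
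$$|\det J|\cdot\det K=\frac{2\mu t_1^2}{\ka M}.$$
Both factors on the left are bounded, and the right side stays away from 0. Hence $J(\theta_*)$ is invertible and $K_*$ is positive definite.

Near $\theta_*$, define the tame functions
$$\widehat T_i=\frac{d_i}{1+d_i}-S_i(x,d)-t_i.$$
By (b), $\widehat T_i=T_i\circ\Psi$ near the points of the path. Suppose that $\theta_*$ is not critical. Then $\Psi$ is locally invertible at $\theta_*$, and $\widehat T_i\circ\Psi^{-1}$ continues $T_i$ analytically to a neighbourhood of $P_*$. By~\eqref{eq:KL} the matrix $L$ is invertible at $P_*$. The implicit function theorem, applied to~\eqref{eq:net}, continues $D(x)$ analytically past $x_*$. By Pringsheim's theorem $x_*<R$. The path $\Psi^{-1}(P(x))$ then satisfies (a), (b), (c) slightly beyond $x_*$, which contradicts maximality.
\end{proof}

\subsection{The fold}
Fix an accumulation point $\theta_*$, and let $\de$ be given by Lemma~\ref{lem:kernel}. The kernel of $\dd\Psi$ at $\theta_*$ is spanned by $\de$. Rewrite~\eqref{eq:form} as
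$$X'(1)\;\dd\big(X(1)\big)=\widetilde\vartheta\cdot\dd\Psi,\qquad\widetilde\vartheta=\vartheta J^{-1}.$$
At $\theta_*$ the covector $\widetilde\vartheta$ annihilates the image of $\dd\Psi$. Restrict the identity to the line through $\theta_*$ with direction $\de$, and differentiate at $\theta_*$. This gives
$$\widetilde\vartheta\cdot\de^2\Psi=\de X'(1)\,\de X(1)\neq0.$$
So $\Psi$ has a fold at $\theta_*$. By the Morse lemma with parameters, there are analytic coordinates $(s,s_2,s_3)$ centred at $\theta_*$ and $(\varphi,s_2,s_3)$ centred at $P_*$ in which $\Psi$ is given by $\varphi=s^2$. The vector $\de$ is a multiple of $\partial_s$.

The set of accumulation points of the path is connected and lies in $\Psi^{-1}(P_*)$, where $\theta_*$ is isolated. Hence $\theta(x)\to\theta_*$. On the path $s\neq0$, and we may assume $s>0$. A tame function satisfies $\partial_s=0$ on $\{s=0\}$. Separating the even and odd parts of $\widehat T_i$ in $s$ therefore gives
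\begin{equation}\label{eq:Tsing}
T_i=A_i+\varphi^{3/2}E_i
\end{equation}
near the points $P(x)$ with $x$ close to $x_*$. Here $A_i$ and $E_i$ are analytic near $P_*$.

\begin{claim}\label{claim:E}
The numbers $E_0(P_*)$ and $E_1(P_*)$ are not both zero.
\end{claim}

\begin{proof}
Suppose they are. View the first partial derivatives of~\eqref{eq:Tsing} with respect to $(x,d_0,d_1)$ as analytic functions of $\theta$. They are then annihilated by $\de$ at $\theta_*$, as are $x$, $d_i$ and $\widehat T_i$.

By~\eqref{eq:t} and~\eqref{eq:U}, the quantities $\ka$, $\si$ and $M$ are analytic functions of $(x,d,\widehat T)$. So $\de$ annihilates their first partial derivatives with respect to $(x,d_0,d_1)$. It thus annihilates $J^{-1}$, hence $J$, hence $M_x$ and $M_\ka$. Now~\eqref{eq:euler} gives $\de a_0=0$, which contradicts Lemma~\ref{lem:kernel}.
\end{proof}

\begin{claim}\label{claim:trans}
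There is $c>0$ such that $\varphi(P(x))\geq c\,(x_*-x)$ for $x<x_*$ close to $x_*$.
\end{claim}

\begin{proof}
The series $T_i$ are analytic in the open box $\{|x|<x_*,\ |d_i|<D_i(x_*)\}$. The functions $D_i$ are convex and strictly increasing. So this box contains a ball of radius $c'(x_*-x)$ centred at $P(x)$, for some fixed $c'>0$.

Suppose that the ball meets the surface $\{\varphi=0\}$. Then~\eqref{eq:Tsing} extends along the segment from $P(x)$ to the nearest point of the surface, and this segment is normal to the surface. By Claim~\ref{claim:E}, one of the $T_i$ has an unbounded second derivative on the segment. This is impossible inside the box. So $P(x)$ is at distance at least $c'(x_*-x)$ from the surface, and the claim follows because $\dd\varphi\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
In~\eqref{eq:net} replace $T_i$ by $A_i+\zeta E_i$, where $\zeta$ is a new variable. Since $L$ is invertible at $P_*$, the new system has a unique local analytic solution $D=\Delta(x,y,\zeta)$ near $(x_*,1,0)$. At that point
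$$\partial_\zeta\Delta=\tfrac12L^{-1}(E_0,E_1)^{\mathsf T}\neq0$$
by Claim~\ref{claim:E}. Along the path we have $\zeta=s^3$ and
\begin{equation}\label{eq:s}
s^2=\varphi\big(x,\Delta(x,y,s^3)\big)
\end{equation}
with $y=1$. The right side is then $\lambda(x_*-x)+O\big((x_*-x)^2+s^3\big)$ for some constant $\lambda$. Claim~\ref{claim:trans} forces $\lambda>0$.

We can therefore solve~\eqref{eq:s} for $x$. The solution is analytic in $(y,s)$ and has the form
$$x=R_*(y)-\lambda(y)^{-1}s^2+O(s^3),\qquad R_*(1)=x_*,\quad\lambda(1)=\lambda.$$
Hence $s$ is an analytic function of $y$ and $Z=\sqrt{1-x/R_*(y)}$, with a simple zero at $Z=0$. Separating even and odd powers of $Z$ gives
$$\Delta_i(x,y,s^3)=F_i(x,y)+H_i(x,y)Z^3,\qquad(H_0,H_1)(x_*,1)\neq(0,0).$$

Fix $x_1<x_*$ close to $x_*$. The series $D(x,y)$ converges near $(x_1,1)$, because the number of edges is at most linear in the number of vertices. Near this point it coincides with the function just constructed, by~\eqref{eq:Tsing} and uniqueness in the implicit function theorem. So for real $y$ near 1, it continues analytically along $[0,R_*(y))$ and is singular at $R_*(y)$. By Pringsheim's theorem $R_*(y)=R(y)$, which proves (ii). In particular $x_*=R$, and (i) follows from Lemmas~\ref{lem:bounds} and~\ref{lem:limit}.
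\end{proof}

\section{Additional remarks}

\titre{Numerical values.}
The proof shows that $R=x(\theta_*)$, where the admissible point $\theta_*$ solves the three equations
$$w=(1-\si)(1-p)^2,\qquad2\log\frac{1+d_i}{1+i}=\frac{d_i}{1+d_i}+S_i(x,d)-t_i\quad(i=0,1).$$
Here $x$, $t_i$ and $d_i$ are given by~\eqref{eq:param}, \eqref{eq:t} and~\eqref{eq:U}, and the constant terms $M$ and $m_2$ are evaluated by residues. Solving numerically gives $p\approx0.737$, $\si\approx-0.018$ and $R\approx0.1095$. The first terms $B'(x)=x+x^3/2+5x^4/12+\cdots$ then give $\gamma\approx10.2$, and a limiting probability of connectedness $e^{-C(\rho)}\approx0.90$. We have not certified these decimals, and they are not used above.

As a check on the parametrization, take the critical point $(p,v,\si)=(\frac12,1,0)$ of $\Omega$, where $X'(1)=0$. It gives $x=1$, $\ka^2=1/8$, $M=5/4$ and $t_1=25/128$. This agrees with the known growth rates $8$ and $128/25$ of bipartite maps and of nonseparable bipartite maps; see~\cite{NRR}.

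\titre{The probability of being bipartite.}
The polynomial factor in Theorem~\ref{thm:main} is the same as for all planar graphs~\cite{GN}. Hence a uniformly random planar graph on $n$ vertices is bipartite with probability asymptotic to a positive constant times $(\gamma/\gamma_0)^n$.

\end{document}
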